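\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\met}{\mathbf g}
\newcommand{\mat}[1]{\begin{pmatrix}#1\end{pmatrix}}

\begin{document}

\title[A Markov equation for symmetric CMC surfaces]{A Markov equation for symmetric CMC surfaces of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

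\begin{abstract}
We classify the immersed CMC surfaces of genus $g\geq2$ in the $3$-sphere which have the rotational symmetries of Lawson's surface $\xi_{g,1}$. They correspond to triples of holomorphic functions on $\C^*$ which solve
\[X_1^2+X_2^2+X_3^2-2X_1X_2X_3=\sin^2\tfrac{\pi}{g+1},\]
are real on the unit circle, grow like hyperbolic cosines at the origin and take prescribed values at two points. Neither a monodromy map nor the Narasimhan--Seshadri section appears in these conditions. The conformal type and the area are read off from the growth. We solve the equation by a non-perturbative argument and obtain, in every genus, infinitely many families of closed CMC surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Tori of constant mean curvature (CMC) were classified by Pinkall and Sterling \cite{PS}, Hitchin \cite{Hi} and Bobenko \cite{Bo}. Their classification is useful because it is explicit. The spectral data of a torus are objects of complex function theory, and no differential equation has to be solved to decide whether given data are admissible. For surfaces of higher genus, such as Lawson's minimal surfaces $\xi_{g,1}$ \cite{L}, we know of no comparable description, even under symmetry assumptions.

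A CMC surface in $S^3$ is encoded in a family of flat $\SL(2,\C)$ connections, parametrized by $\lambda\in\C^*$. The family has a simple pole at $\lambda=0$, is unitary for $|\lambda|=1$, and is trivial at two Sym points. The spectral curve theory of Heller \cite{He} and of Heller, Heller and Schmitt \cite{HHS} makes the pole explicit, but expresses unitarity through the Narasimhan--Seshadri section, which is not known. The DPW method \cite{DPW} leads to an equally transcendental monodromy problem. These problems have been solved by perturbation, near tori in \cite{HHS} and near infinite genus in \cite{HHT}; see \cite{CHHT} for the resulting expansions of the Lawson surfaces. Further families in genus two were found numerically in \cite{HS}. The search for data satisfying the unitarity condition is the central problem of \cite{HHS}.\\

In this paper we remove the transcendental condition for surfaces with the rotational symmetries of $\xi_{g,1}$. We describe the connections by three traces $X_1,X_2,X_3$. These satisfy the Markov type equation of the abstract, and unitarity means $-1<X_j<1$. What is not clear is how the traces can detect the pole at $\lambda=0$, since they carry no information on a Riemann surface. Our main result, Theorem \ref{main}, shows that the pole is equivalent to the growth condition
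\[X_j(\lambda)=\cosh\frac{\omega_j}{\sqrt\lambda}+o\big(e^{|\Re(\omega_j/\sqrt\lambda)|}\big),\qquad \omega_1+\omega_2+\omega_3=0 .\]
Every solution with this growth comes from exactly one solution of the Gauss equation, and $\omega_2/\omega_1$ is its conformal type. The surface closes if $(X_1,X_2,X_3)$ takes two prescribed values on the unit circle, and its area is given by the next term of the expansion (Theorem \ref{area}).

The new data can be constructed without a small parameter. For every $g\geq2$ and $m\geq2$ we obtain a family of closed CMC surfaces of genus $g$ whose mean curvature takes all values between $\cot\frac{\pi}{2m-2}$ and $\cot\frac{\pi}{2m}$ (Theorem \ref{families}). The corresponding solutions of the Markov equation exist for every value of the flow parameter $\rho\in\,]0,\frac12[$ of \cite{HHS}. We do not decide which of these surfaces are embedded. Nor do we prove the conjecture of \cite{HHS} that $\xi_{2,1}$ is the only embedded minimal surface of genus two; see \cite{EP} for that problem.\\

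Several ideas come from elsewhere. Trace coordinates are used to test unitarity in \cite{HHT}. That monodromy data should be determined by functional relations and asymptotics is the principle behind the work of Gaiotto, Moore and Neitzke \cite{GMN} and of Lukyanov and Zamolodchikov \cite{LZ} on the harmonic map equation with noncompact target. Parametrizing representations by projective structures on a varying Riemann surface goes back to Hejhal \cite{Hej}. The entire functions of Section \ref{solving} are those of MacLane \cite{Mac} and of Marchenko and Ostrovskii \cite{MO}.

Section \ref{setup} introduces the symmetric surfaces and their traces. In Section \ref{lame} we invert the monodromy map of the Lam\'e equation for large energy. Section \ref{spectral} contains the classification and the area formula, and Section \ref{solving} the construction of the families.

\section{Integrable surface theory}\label{setup}

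Throughout, $k=g+1\geq3$ and
\[c=\cos\tfrac\pi k,\qquad s=\sin\tfrac\pi k .\]
The weight used in \cite{HHS} is $\rho=\frac12-\frac1k$, so that $c=\sin\pi\rho$.

\subsection{Symmetric surfaces}
Let $\omega=(\omega_1,\omega_2)\in\C^2$ with $\Im(\omega_2/\omega_1)>0$. Put $\omega_3=-\omega_1-\omega_2$ and $\Lambda=\Z\omega_1+\Z\omega_2$. We regard the sphere $(\C/\Lambda)/\{z\sim-z\}$ as an orbifold with a point of order $k$ at $z=0$ and points of order $2$ at the half periods. Its universal covering $U_\omega$ is a disc, with deck group
\[\Gamma=\langle\iota_1,\iota_2,\iota_3\mid \iota_j^2=(\iota_1\iota_2\iota_3)^k=1\rangle .\]
The triangle with vertices $0,\omega_1,\omega_1+\omega_2$ lifts to a fundamental domain, and $\iota_j$ is the half-turn about the midpoint $P_j$ of the side $\omega_j$. Thus $\iota_2\iota_3$ is the translation by $\omega_1$ along the line through $P_2$ and $P_3$, which avoids $\Lambda$. The same holds after cyclic permutation.

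Away from the points of order $k$ we use $z$ as a local coordinate on $U_\omega$. At these points we use $t$, where $t^k=z^2$. Every $\Gamma$-invariant complex structure on the oriented disc is equivariantly isomorphic to some $U_\omega$. The invariant holomorphic quadratic differentials are the multiples of $dz^2$.

We call a conformal CMC immersion $f\colon U_\omega\to S^3$ \emph{symmetric} if it is equivariant with respect to a homomorphism $\Gamma\to\SO(4)$. We call it \emph{Lawson symmetric} if, up to an isometry of $S^3\subset\C^2$, the generators $\iota_1,\iota_2,\iota_3$ act by
\begin{equation}\label{G}
(a,b)\mapsto(\bar a,\bar b),\qquad (a,b)\mapsto(e^{2\pi i/k}\bar a,-\bar b),\qquad (a,b)\mapsto(a,-b).
\end{equation}
These maps generate a group of order $4k$, namely the rotation subgroup of the reflection group of $\xi_{g,1}$. The kernel of \eqref{G} is torsion free. Hence a Lawson symmetric $f$ descends to a closed surface $M$ of Euler characteristic $4k(\frac1k-\frac12)$, that is, of genus $g$. No reflection symmetry is assumed.

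\subsection{The associated family}
By a \emph{solution of the Gauss equation} we mean a pair $(\omega,\met)$, where $\met$ is a $\Gamma$-invariant conformal metric on $U_\omega$ of curvature $1-|Q|^2_\met$, and $Q=4dz^2$. We identify $(\omega,\met)$ with $(-\omega,\met)$ via $z\mapsto-z$. In a holomorphic coordinate $v$ write $\met=e^{2u}|dv|^2$ and $Q=q\,dv^2$. The equation $\Delta u=-e^{2u}+|q|^2e^{-2u}$ is the flatness of
\begin{equation}\label{Lax}
\Omega=\frac12\mat{u_v&\lambda^{-1}e^u\\ qe^{-u}&-u_v}dv+\frac12\mat{-u_{\bar v}&-\bar qe^{-u}\\-\lambda e^u&u_{\bar v}}d\bar v .
\end{equation}
Let $F$ solve $dF=F\Omega$, be holomorphic in $\lambda\in\C^*$, and lie in $\SU(2)$ for $|\lambda|=1$. A change of coordinate multiplies $F$ on the right by a diagonal unitary matrix independent of $\lambda$. For $\lambda_1\neq\lambda_2\in S^1$ the map
\begin{equation}\label{Sym}
f=F_{\lambda_1}F_{\lambda_2}^{-1}\colon U_\omega\to\SU(2)=S^3
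\end{equation}
is a conformal immersion of mean curvature $H=\pm i\frac{\lambda_1+\lambda_2}{\lambda_1-\lambda_2}$ with induced metric $\met/(1+H^2)$. Every symmetric CMC immersion arises in this way \cite{Hi,Bo}. Here we use that its Hopf differential is nonzero by the Gauss--Bonnet theorem, and can be normalized by scaling $\omega$.

Put $D=\diag(i,-i)$ and
\[J_j(\lambda)=F(P_j,\lambda)\,D\,F(P_j,\lambda)^{-1}.\]
In the coordinate $z$ we have $\iota_j^*\Omega=D\Omega D^{-1}$, and hence $F\circ\iota_j=J_jFD^{-1}$. Consequently
\begin{equation}\label{equiv}
f\circ\iota_j=J_j(\lambda_1)\,f\,J_j(\lambda_2)^{-1},
\end{equation}
and the monodromy along $\iota_2\iota_3$ is $-J_2J_3$. The \emph{traces} of $(\omega,\met)$ are the holomorphic functions
\begin{equation}\label{traces}
X_1=-\tfrac12\tr J_2J_3,\qquad X_2=-\tfrac12\tr J_3J_1,\qquad X_3=-\tfrac12\tr J_1J_2
\end{equation}
on $\C^*$. We shall see that $\tr J_1J_2J_3=\pm2c$.

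\begin{Lem}\label{gram}
If $J_1,J_2,J_3\in\SL(2,\C)$ are trace free and $\tr J_1J_2J_3=\pm2c$, then the numbers \eqref{traces} satisfy
\begin{equation}\label{markov}
X_1^2+X_2^2+X_3^2-2X_1X_2X_3=s^2 .
\end{equation}
Conversely, a solution of \eqref{markov} and a choice of the sign determine such a triple, up to conjugation by a unique element of $\PGL(2,\C)$. The triple is conjugate into $\SU(2)$ if and only if $X_1,X_2,X_3\in\,]-1,1[$.
\end{Lem}
\begin{proof}
The $J_j$ are unit vectors of $\mathfrak{sl}(2,\C)$ for the form $-\frac12\tr(AB)$. Their inner products are the $X_j$, and their determinant is $\pm\frac12\tr J_1J_2J_3$. So \eqref{markov} says that the Gram determinant is $c^2\neq0$. A basis is determined by its Gram matrix and its determinant up to a unique element of $\SO(3,\C)=\PGL(2,\C)$. It can be moved into $\mathfrak{su}(2)$ exactly when the Gram matrix is real and positive definite.
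\end{proof}

\section{Families of Lam\'e equations}\label{lame}

\subsection{Lam\'e frames}
A \emph{positive gauge} is a locally defined smooth map $B(p,\lambda)\in\SL(2,\C)$ which is holomorphic in $\lambda$ near $0$ and upper triangular at $\lambda=0$. Put $\kappa=\frac1{k^2}-\frac14$. For a holomorphic germ $\lambda\mapsto\omega(\lambda)$ with $\omega(0)=\omega$, consider on $U_{\omega(\lambda)}$ the system
\begin{equation}\label{system}
d\Psi=\Psi\mat{0&\lambda^{-1}\\ P&0}dz,\qquad P=1+\lambda\kappa\,\wp(z;\omega(\lambda)).
\end{equation}
Its second column solves the Lam\'e equation $y''=(\lambda^{-1}+\kappa\wp)y$.

A change of coordinate preserves the shape of \eqref{system} after a lower triangular gauge which is polynomial in $\lambda$ and diagonal at $\lambda=0$. In the coordinate $t$ the Schwarzian derivative of $z=t^{k/2}$ cancels the pole of $\wp$, and
\[P=(dz/dt)^2\big(1+\lambda\kappa(\wp-z^{-2})\big)\]
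is holomorphic in $(t,\lambda)$. So the system is regular on all of $U_{\omega(\lambda)}$.

A \emph{motion} is a smooth family of $\Gamma$-equivariant diffeomorphisms $w_\lambda\colon U_\omega\to U_{\omega(\lambda)}$, with $w_0=\mathrm{id}$, which is holomorphic in $\lambda$ in the charts $z$ and $t$. Motions exist. Take $z+\sum_{j=1}^2(\omega_j(\lambda)-\omega_j)\chi_j(z)$, where the $\chi_j$ are smooth and odd, are locally constant near $\frac12\Lambda$, and satisfy $\chi_j(z+\omega_l)=\chi_j(z)+\delta_{jl}$.

A \emph{Lam\'e frame} is the pullback, by a motion, of a solution of \eqref{system} which is holomorphic in $\lambda$ for small $\lambda\neq0$. In a coordinate $v$ on $U_\omega$ it satisfies
\begin{equation}\label{pole}
\Psi^{-1}d\Psi=\lambda^{-1}\mat{0&1\\0&0}dv+(\text{terms holomorphic at }\lambda=0).
\end{equation}
A change of the motion changes $\Psi$ by a positive gauge. Indeed, two motions differ in a chart by $\lambda\delta(p,\lambda)$ with $\delta$ holomorphic in $\lambda$. Transport along the segment between them solves a linear equation with coefficient $\delta\left(\begin{smallmatrix}0&1\\ \lambda P&0\end{smallmatrix}\right)$, which is holomorphic in $\lambda$ and upper triangular at $\lambda=0$.

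As before, $J_j=\Psi(P_j)D\Psi(P_j)^{-1}$ satisfies $\Psi\circ\iota_j=J_j\Psi D^{-1}$ in the coordinate $z$. At $z=0$ the Lam\'e equation has the solutions $z^{1/2\pm1/k}(1+O(z^2))$, and $\iota_1\iota_2\iota_3$ is a half-turn about a lattice point. Hence $\tr J_1J_2J_3=\pm2c$. So the \emph{traces of the germ}, defined by \eqref{traces}, solve \eqref{markov}.

\subsection{Inverting the monodromy map}
From now on $\lambda=\xi^2$. Let $\eta_j=\zeta(z+\omega_j)-\zeta(z)$ be the quasi-periods of the Weierstrass function $\zeta$ of $\Lambda$, so that $\eta_1\omega_2-\eta_2\omega_1=2\pi i$.

\begin{Lem}\label{expansion}
The traces of a germ $\omega(\lambda)$ satisfy
\begin{equation}\label{second}
X_j=\cosh\frac{\omega_j}\xi+b_j\,\xi\sinh\frac{\omega_j}\xi+O\big(|\xi|^2e^{|\Re(\omega_j/\xi)|}\big),\qquad b_j=\omega_j'(0)-\frac{\kappa\eta_j}2 .
\end{equation}
\end{Lem}
\begin{proof}
Let $L_j(A)$ be half the trace of the monodromy of $y''=(1+\kappa\wp(z;A))y$ along the period $A_j$, where $A_3=-A_1-A_2$. Scaling $z$ gives $X_j=L_j(\omega(\lambda)/\xi)$.

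Along the line $z=z_0+xA_j$ through two of the midpoints the equation reads $y_{xx}=(A_j^2+V)y$. Here $V=\kappa A_j^2\wp$ is bounded as long as $A_2/A_1$ stays in a compact subset of the upper half plane, and $\int_0^1V\,dx=-\kappa A_j\eta_j(A)$. Picard iteration gives
\begin{equation}\label{hill}
L_j(A)=\cosh A_j-\tfrac12\kappa\,\eta_j(A)\sinh A_j+O\big(|A|^{-2}e^{|\Re A_j|}\big).
\end{equation}
Since $\eta_j$ is homogeneous of degree $-1$, the claim follows.
\end{proof}

\begin{Lem}\label{inversion}
Let $X_1,X_2,X_3$ be holomorphic for small $\lambda\neq0$, solve \eqref{markov}, and satisfy
\begin{equation}\label{growth}
X_j=\cosh\frac{\omega_j}\xi+o\big(e^{|\Re(\omega_j/\xi)|}\big)\qquad(\xi\to0,\ j=1,2,3).
\end{equation}
Then they are the traces of exactly one germ $\omega(\lambda)$ with $\omega(0)=\omega$.
\end{Lem}
\begin{proof}
The $\omega_j$ are pairwise independent over $\R$. So there is $\delta>0$ such that for every $\xi$ at least two indices $i,j$ satisfy $|\Re(\omega_n/\xi)|\geq\delta/|\xi|$. Let $\epsilon_n$ be the sign of this real part.

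Use $(A_i,A_j)$ as coordinates. On the polydisc of radius $2$ about $(\omega_i,\omega_j)/\xi$, formula \eqref{hill} gives
\[\log 2L_n(A)=\epsilon_nA_n+O(|\xi|),\q\quad n=i,j .\]
By the Cauchy estimates the derivatives of the error are $O(|\xi|)$ on the polydisc of radius $1$. Moreover $\log2X_n=\epsilon_n\omega_n/\xi+o(1)$. By the contraction principle the equations $L_i(A)=X_i$, $L_j(A)=X_j$ have exactly one solution $A$ in the smaller polydisc. It depends holomorphically on $\xi$, and $A=\omega/\xi+o(1)$.

Let $l$ be the third index. By \eqref{markov}, both $X_l$ and $L_l(A)$ are roots of one quadratic equation, and the two roots of this equation add up to $2X_iX_j$. The quotients $X_l/(2X_iX_j)$ and $L_l(A)/(2X_iX_j)$ are both $1+o(1)$ if $\epsilon_i=\epsilon_j$, and both $o(1)$ otherwise. Their sum is therefore not $1$, and so $X_l=L_l(A)$.

Thus $A$ solves all three equations, and by uniqueness it does not depend on the choice of $i,j$. We obtain a holomorphic function $A(\xi)$ on a punctured disc. It is odd, because $L_n(-A)=L_n(A)$. Hence $\omega(\lambda)=\xi A(\xi)$ is holomorphic in $\lambda$ and tends to $\omega$, which gives the germ. Any other germ with the value $\omega$ at $0$ leads to a point of the same polydisc, and so agrees with this one.
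\end{proof}

\section{Spectral theory}\label{spectral}

\begin{Def}
A \emph{spectral triple} consists of holomorphic functions $X_1,X_2,X_3\colon\C^*\to\C$ such that
\begin{enumerate}
\item the Markov equation \eqref{markov} holds;
\item $X_j(S^1)\subset\,]-1,1[$ for $j=1,2,3$;
\item \eqref{growth} holds for some $\omega$ with $\Im(\omega_2/\omega_1)>0$.
\end{enumerate}
\end{Def}
Condition (3) determines each $\omega_j$ up to sign. Since their sum vanishes, it determines $\pm\omega$.

\begin{The}\label{main}
Taking traces is a bijection from the set of solutions $(\omega,\met)$ of the Gauss equation onto the set of spectral triples. The periods $\omega$ of a solution are those in \eqref{growth}.
\end{The}

\subsection{A normal form at $\lambda=0$}
\begin{Lem}\label{normal}
For every solution $(\omega,\met)$ there is a germ $\omega(\lambda)$ with $\omega(0)=\omega$, and a Lam\'e frame $\Psi$, such that $F$ and $\Psi$ differ by positive gauges and have the same matrices $J_j$. Moreover
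\begin{equation}\label{KS}
\omega_1\omega_2'(0)-\omega_2\omega_1'(0)=\frac i2\int_{\C/\Lambda}|Q|_\met^2\,dA_\met .
\end{equation}
\end{Lem}
\begin{proof}
The upper right entry of \eqref{Lax} is $\frac12\lambda^{-1}e^u(dv+\mu_\lambda d\bar v)$, with the smooth invariant Beltrami coefficient $\mu_\lambda=-\lambda\bar qe^{-2u}$. For small $\lambda$ the Ahlfors--Bers theorem \cite{AB} provides a germ $\omega(\lambda)$ and a motion $w_\lambda$ which solves the Beltrami equation for $\mu_\lambda$. Let $w$ denote $w_\lambda$ in a chart. The entry is then $\lambda^{-1}h\,dw$, where $h$ is holomorphic in $\lambda$ and does not vanish at $\lambda=0$.

After the gauge $\diag(h^{1/2},h^{-1/2})$ this entry is $\lambda^{-1}dw$, and the other entries are holomorphic at $\lambda=0$. By flatness the upper left entry has the form $a\,dw$. The gauge $\left(\begin{smallmatrix}1&0\\-\lambda a&1\end{smallmatrix}\right)$ removes it. Using flatness again, we arrive at
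\[\mat{0&\lambda^{-1}\\ \tilde P&0}dw,\]
where $\tilde P$ is holomorphic in $(w,\lambda)$ and $\tilde P\,dw^2=Q/4$ at $\lambda=0$.

These gauges preserve the line spanned by the second column of $F$. This line defines an equivariant map to $\mathbb{CP}^1$ with Schwarzian derivative $-2\tilde P/\lambda$. The equation $y''=\kappa\wp y$ also defines an invariant projective structure on $U_{\omega(\lambda)}$. The two structures differ by an invariant holomorphic quadratic differential. In the chart $z$ we therefore have $\tilde P=E(\lambda)+\lambda\kappa\wp$, with $E$ holomorphic and $E(0)=1$. Multiplying $w_\lambda$ and $\omega(\lambda)$ by $\sqrt{E}$ gives \eqref{system}. For both frames, $J_j$ is the lift of the monodromy of $\iota_j$ which acts by $-i$ on the second column at $P_j$. So these matrices agree.

Finally, the bilinear relations give
\[\omega_1\omega_2(\lambda)-\omega_2\omega_1(\lambda)=\int_{\C/\Lambda}dz\wedge dw_\lambda=-2i\int_{\C/\Lambda}\mu_\lambda\,\partial_zw_\lambda\,dx\,dy .\]
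In the coordinate $z$ we have $\mu_\lambda=-4\lambda e^{-2u}$ and $|Q|^2_\met\,dA_\met=16e^{-2u}dx\,dy$. Differentiating at $\lambda=0$ yields \eqref{KS}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\emph{The traces form a spectral triple.} By Lemma \ref{normal} and analytic continuation, $\tr J_1J_2J_3$ is a constant $\pm2c$ on $\C^*$. Lemma \ref{gram} gives (1) and (2), and Lemma \ref{expansion} gives (3).\\

\emph{Injectivity.} Let $F$ and $\tilde F$ belong to two solutions with the same traces. Their periods agree. By Lemmas \ref{normal} and \ref{inversion} so do their germs. Hence $\tilde F=CFB$ for small $\lambda\neq0$, where $C=C(\lambda)$ and $B$ is a positive gauge.

The matrix $C$ conjugates the triple $(J_j)$ to $(\tilde J_j)$. By Lemma \ref{gram} it extends holomorphically to $\C^*$ and is unitary on $S^1$. So $B=F^{-1}C^{-1}\tilde F$ is holomorphic on $\C$ and unitary on $S^1$. By reflection and Liouville's theorem it is independent of $\lambda$, and hence diagonal and unitary. Comparing the residues of \eqref{Lax} gives $u=\tilde u$.\\

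\emph{Surjectivity.} Let a spectral triple be given. By Lemma \ref{inversion} it consists of the traces of a germ. Let $\Psi$ be a Lam\'e frame of this germ.

We first construct a unitary representative of its monodromy. By Lemma \ref{gram}, the triples of matrices with traces $X_j(\lambda)$, and with the same value of $\tr J_1J_2J_3$ as $\Psi$, form a holomorphic principal $\PGL(2,\C)$-bundle over $\C^*$. It is trivial by Grauert's theorem \cite{Gr}. Let $(J_j(\lambda))$ be a section.

For $|\lambda|=1$ the $J_j$ preserve a unique positive Hermitian matrix $h$ of determinant $1$, which is real analytic in $\lambda$. Factorize $h=b^*b$ with $b$ holomorphic and invertible on the closed unit disc \cite[Chapter 8]{PrS}, and replace $J_j$ by $bJ_jb^{-1}$. Then $J_j$ is holomorphic for $0<|\lambda|\leq1$ and unitary on $S^1$. It extends to $\C^*$ by reflection.

For small $\lambda\neq0$ a unique $C(\lambda)\in\PGL(2,\C)$ conjugates the triple of $\Psi$ to $(J_j)$. Conjugating the $J_j$ by $\diag(\lambda,1)$ preserves unitarity and changes the class of $C$ in $\pi_1\PGL(2,\C)=\Z_2$. So we may assume that $C$ lifts to $\SL(2,\C)$. Replacing $\Psi$ by $C\Psi$, we have $\Psi\circ\iota_j=J_j\Psi D^{-1}$.

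Now apply the Iwasawa decomposition on a small circle $|\lambda|=\varepsilon$ \cite{McI,DPW}. It gives a unique and smooth factorization $\Psi=FB$ with the following properties. The factor $F$ is holomorphic for $\varepsilon\leq|\lambda|\leq1/\varepsilon$ and unitary on $S^1$. The factor $B$ is holomorphic for $|\lambda|\leq\varepsilon$, and $B|_{\lambda=0}$ is upper triangular with positive diagonal. By uniqueness, $F\circ\iota_j=J_jFD^{-1}$, and a change of chart changes $F$ by a diagonal unitary matrix independent of $\lambda$.

By \eqref{pole} the form
\[\Omega=F^{-1}dF=B(\Psi^{-1}d\Psi)B^{-1}-dB\,B^{-1}\]
has a simple pole at $\lambda=0$. Its residue is $\frac12e^u\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)dv$ for a smooth real function $u$. It is skew-Hermitian on $S^1$, so by reflection
\[\Omega=\mat{\alpha&\frac12\lambda^{-1}e^udv-\bar\beta\\ \beta-\frac12\lambda e^ud\bar v&-\alpha}\]
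with $\alpha$ imaginary and $\alpha,\beta$ independent of $\lambda$. The coefficient of $\lambda^{-1}$ in $d\Omega+\Omega\wedge\Omega=0$ shows that $\beta\wedge dv=0$ and $\alpha=\frac12(u_vdv-u_{\bar v}d\bar v)$. So $\Omega$ has the form \eqref{Lax}.

The coefficient of $\lambda^{-1}$ in the determinant of the $(1,0)$-part is unchanged by positive gauges. Comparing with \eqref{system} gives $q\,dv^2=4dz^2$. Therefore $\met=e^{2u}|dv|^2$ is a $\Gamma$-invariant solution of the Gauss equation. Its matrices $F(P_j)DF(P_j)^{-1}$ are the $J_j$, so its traces are the given ones.\qed

\subsection{Closing condition and area}
\begin{Cor}\label{closing}
The Lawson symmetric CMC immersions of genus $g$ are exactly the maps \eqref{Sym} given by a spectral triple and two points $\lambda_1,\lambda_2\in S^1$ with
\begin{equation}\label{close}
(X_1,X_2,X_3)(\lambda_1)=(0,0,\mp s),\qquad (X_1,X_2,X_3)(\lambda_2)=(0,0,\pm s).
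\end{equation}
\end{Cor}
\begin{proof}
Identify $(a,b)$ with the quaternion $a+b\mathbf j$, and put $\phi_\pm=\frac\pi2\pm\frac\pi k$. The maps \eqref{G} are $x\mapsto J_j^+x(J_j^-)^{-1}$, where
\[(J_1^\pm,J_2^\pm,J_3^\pm)=(\mathbf j,\ e^{\mathbf i\phi_\pm}\mathbf j,\ \mathbf i).\]
These two triples have traces $(0,0,\mp s)$, and both have $\tr J_1J_2J_3=-2c$. By \eqref{equiv}, Lawson symmetry implies \eqref{close}.

Conversely, assume \eqref{close}. Changing the sign of some $J_j$ at both Sym points does not affect \eqref{equiv}. Using $J_1$ we can arrange $X_3(\lambda_1)=-s$. Using $J_3$ we can then arrange $\tr J_1J_2J_3=-2c$ at both points. By Lemma \ref{gram} the two triples are conjugate in $\SU(2)$ to $(J_j^+)$ and $(J_j^-)$.
\end{proof}

\begin{The}\label{area}
Every spectral triple has an expansion \eqref{second}. If \eqref{close} holds, the closed surface satisfies
\[\int_M(1+H^2)\,dA=-4ik\,(\omega_1b_2-\omega_2b_1)-\frac{\pi(k-2)(3k-2)}k .\]
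\end{The}
\begin{proof}
The expansion follows from Lemmas \ref{inversion} and \ref{expansion}. Let $I$ be the integral in \eqref{KS}. By \eqref{second}, \eqref{KS} and Legendre's relation,
\[\omega_1b_2-\omega_2b_1=\tfrac i2I+\pi i\kappa .\]
On $\C/\Lambda$ the metric $\met$ has one cone point, of angle $4\pi/k$. By the Gauss--Bonnet theorem its area is $I-2\pi+4\pi/k$. The $\met$-area of $M$ is $2k$ times as large, and it equals $\int_M(1+H^2)\,dA$.
\end{proof}

\section{Solving the Markov equation}\label{solving}

In this section $c\in\,]0,1[$ is arbitrary and $s=\sqrt{1-c^2}$, until we return to surfaces in Theorem \ref{families}. Completing the square in \eqref{markov} gives
\begin{equation}\label{square}
(X_3-X_1X_2)^2=(1-X_1^2)(1-X_2^2)-c^2 .
\end{equation}
We look for real entire functions $X,Y$ of a variable $\sigma$ such that all but two zeros of
\[R=(1-X^2)(1-Y^2)-c^2\]
are double. Put $\varphi(T)=1-c^2/(1-T^2)$, so that
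\begin{equation}\label{Rphi}
R=(1-Y^2)(\varphi(Y)-X^2)=(1-X^2)(\varphi(X)-Y^2).
\end{equation}
The function $\varphi$ decreases from $s^2$ to $0$ on $[0,s]$, and from $+\infty$ to $1$ on $]1,\infty[$.

\subsection{Entire functions with prescribed critical values}
Let $v=(v_j)_{j\geq1}$ be a bounded sequence of positive numbers with $v_j\geq1$ for large $j$. By MacLane's theorem \cite{Mac}, see also \cite{EY}, there is a unique function
\[\Phi_v(\sigma)=\sigma\prod_{j\geq2}\Big(1-\frac\sigma{x_j}\Big),\qquad 0=x_1<x_2<\dots,\qquad S=\sum_{j\geq2}\frac1{x_j}<\infty,\]
such that the maximum of $|\Phi_v|$ on the \emph{$j$-th lobe} $]x_j,x_{j+1}[$ is $v_j$. The function $\log(-\Phi_v)$ maps the upper half plane conformally onto the comb
\[\{\Im w<0\}\setminus\bigcup_j\{\Im w=-j\pi,\ \Re w\leq\log v_j\}.\]
A priori such a map gives an additional factor $e^{-\gamma\sigma}$ with $\gamma\geq0$, but $\gamma=0$ because $v_j\geq1$ for large $j$. On the first lobe we have $\Phi_v\leq\sigma e^{-S\sigma}$. Hence
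\begin{equation}\label{Sbound}
S\leq\frac1{e\,v_1},\qquad |\Phi_v(\sigma)|\leq|\sigma|e^{S|\sigma|}.
\end{equation}

\begin{Lem}\label{limit}
Consider a sequence of such functions with $v_1$ bounded away from $0$. Suppose that $v_1,\dots,v_{n-1}$ are bounded, and that the $n$-th lobes contain points $y\to\infty$ at which $|\Phi_v|$ is bounded away from $0$. Then, along a subsequence, $x_n$ is bounded and $\Phi_v$ converges locally uniformly to a polynomial of degree $n$.
\end{Lem}
\begin{proof}
By \eqref{Sbound} a subsequence converges. We may assume that exactly $l\leq n$ zeros stay bounded. The limit is then a polynomial of degree $l$ times $e^{-\gamma\sigma}$, where $\gamma=\lim\sum_{j>n}1/x_j$. Since
\[|\Phi_v(y)|\leq Cy^n\exp\Big(-y\sum_{j>n}1/x_j\Big),\]
we have $\gamma=0$. So $v_l\to\infty$, and therefore $l=n$.
\end{proof}

It follows that $\Phi_v$ and its zeros depend continuously on $v$ in the product topology. Here $v$ ranges over a product of compact intervals which are uniformly bounded and, from some index on, lie in $[1,\infty[$. Indeed, by the lemma no zero can escape to infinity. So every limit has the right critical values, and uniqueness applies.

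\begin{Lem}\label{asym}
If $v_j-1$ decays faster than every power of $j$, there is $a>0$ with
\[-\Phi_v(\sigma)=\cos(a\sqrt\sigma)+O\big(|\sigma|^{-1/2}e^{a|\Im\sqrt\sigma|}\big).\]
\end{Lem}
\begin{proof}
Suppose first that $v_j=\cosh h_j\geq1$ for all $j$. Then $\sum j^2h_j^2<\infty$. By \cite{MO}, after an affine change of $\sigma$, the function $-\Phi_v$ is half the discriminant of a Hill operator with square integrable potential. This gives the claim.

In general put $\tilde v_j=\max(v_j,1)$. The combs of $v$ and $\tilde v$ differ in the length of finitely many slits. So they are related by a quasiconformal map which is the identity outside a bounded set. Transfer this map to the half plane and reflect. We obtain $\Phi_v=\Phi_{\tilde v}\circ\psi$ near infinity, where $\psi$ is conformal there. Hence $\psi(\sigma)=a'\sigma+O(1)$ with $a'>0$, and the claim follows.
\end{proof}

\subsection{A fixed point problem}
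Fix $m\geq2$ and $r\in\,]0,s[$. We consider
\[X(\sigma)=-\Phi_v(\sigma),\qquad Y(\sigma)=-\Phi_w(-t\sigma),\]
where $v_j\geq1$ for $j\geq m$, and $w_j\geq1$ for all $j$. The lobes of $X$ lie on the positive axis, where $Y$ is increasing and convex and $Y\geq t\sigma$. The lobes of $Y$ lie on the negative axis, where $X\geq|\sigma|$ and $X$ is decreasing. Let $q_j$ be the critical point of $X$ in its $j$-th lobe.

The scale $t>0$ is fixed as follows. Let $\sigma_*>0$ be the point where $Y=r$, and put
\[\beta=\sigma_*Y'(\sigma_*)\,\frac{|\varphi'(r)|}{2\varphi(r)} .\]
This number does not depend on $t$. By \eqref{Sbound} for $w$, and since $t\sigma_*\leq r<1$, we have $r\leq\sigma_*Y'(\sigma_*)\leq2r$. Hence
\begin{equation}\label{beta}
\tfrac12\beta_0\leq\beta\leq\beta_0:=r|\varphi'(r)|/\varphi(r).
\end{equation}
On the $(m-1)$-th lobe the function
\[\frac{\sigma X'}X=\sum_{j<m}\frac\sigma{\sigma-x_j}-\sum_{j\geq m}\frac{\sigma}{x_j-\sigma}\]
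decreases strictly from a positive limit to $-\infty$. We choose $t$ so that $\sigma_*$ is the point of this lobe where it equals $-\beta$. Then $\sigma_*$ is a critical point of $X^2/\varphi(Y)$.

The first sum is decreasing and at least $1$. The second sum divided by $\sigma$ is increasing. The two sums agree at $q_{m-1}$, and so $\beta\geq\sigma_*/q_{m-1}-1$. As $\log|X|$ is concave in $\log\sigma$ on the lobe, we obtain
\begin{equation}\label{K0}
1\leq v_{m-1}/|X(\sigma_*)|\leq(1+\beta_0)^{\beta_0}=:K_0 .
\end{equation}

Put $\chi(T)=\varphi(T)^{-1/2}$ for $T>1$, and $\chi(T)=0$ for $T\leq1$. This function is continuous and nondecreasing, and $\chi<1$. Define
\[
N_j=\begin{cases}\max|X|/\sqrt{\varphi(Y)}&j\leq m-2,\\ |X(\sigma_*)|/\sqrt{\varphi(r)}&j=m-1,\\ \max|X|\,\chi(Y)&j\geq m,\end{cases}
\qquad\quad N_j'=\max|Y|\,\chi(X).
\]
The maxima are taken over the $j$-th lobe of $X$ for $N_j$, and of $Y$ for $N'_j$. We say that $(X,Y)$ has \emph{type $(m,r)$} if all $N_j$ and $N'_j$ equal $1$. By \eqref{Rphi}, $R$ then has a multiple zero in every lobe of $X$ and in every lobe of $Y$.

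\begin{Pro}\label{fixed}
Pairs of type $(m,r)$ exist for all $c\in\,]0,1[$, $m\geq2$ and $r\in\,]0,s[$. For every compact interval $I\subset\,]0,s[$ there is a connected set of such pairs on which $r$ takes all values in $I$.
\end{Pro}
\begin{proof}
Let $\mathcal K$ be the set of all $(v,w)$ with
\[v_j\in[\sqrt{\varphi(r)},K_0]\ \ (j<m),\qquad v_j\in[1,K_j]\ \ (j\geq m),\qquad w_j\in[1,K_j'].\]
The constants $K_m,K_1'>2$ will be chosen below. We put $K_j=K_m+1$ for $j>m$ and $K_j'=K_1'+1$ for $j>1$. The set $\mathcal K$ is convex, and compact in the product topology.

Define a map on $\mathcal K$ by
\[v_j\mapsto\frac{v_j}{N_j}\ \ (j<m),\qquad v_j\mapsto\min\Big(K_j,\frac{v_j}{N_j}\Big)\ \ (j\geq m),\qquad w_j\mapsto\min\Big(K_j',\frac{w_j}{N'_j}\Big),\]
where a quotient with denominator $0$ is $+\infty$. This map is continuous. For $j\leq m-2$ we have $0<Y<r$ on the lobe, so that $v_j/N_j\in[\sqrt{\varphi(r)},s]$. For $j=m-1$ we use \eqref{K0}, and for the other indices $\chi<1$. So $\mathcal K$ is mapped into itself. The Schauder--Tychonoff theorem gives a fixed point. It remains to show that no $v_j$ with $j\geq m$ equals $K_j$ there, and that no $w_j$ equals $K_j'$.

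Suppose $v_m=K_m$. Then $K_m\leq v_m/N_m\leq1/\chi(Y(q_m))$. As $1/\chi(2)<2$, we get $Y(q_m)<2$, and so $q_m\leq2\sigma_*/r$ by convexity. Write $X=\Pi G$, where $\Pi$ is a polynomial of degree $m$ and $G=\prod_{j>m}(1-\sigma/x_j)$. The factor $G$ is positive and decreasing on $[0,q_m]$. Therefore
\[v_m\leq C\max_{[0,\sigma_*]}|\Pi|\cdot G(q_m)\leq C\max_{[0,\sigma_*]}|X|\leq CK_0 ,\]
where $C$ depends only on $m$ and $r$. This is impossible if we choose $K_m>CK_0$.

Hence $N_m=1$. At some point of the $m$-th lobe we thus have $Y>1$ and $\varphi(Y)=X^2\leq K_m^2$. On all later lobes $\varphi(Y)\leq K_m^2$ as well, so $v_j\leq K_m<K_j$ for $j>m$.

Suppose $w_1=K_1'$. In the same way, $X(q)<2$ at the first critical point $q$ of $Y$. So $|q|<2$ and $w_1\leq t|q|<2t$. On the other hand $\sigma_*\geq q_1\geq v_1\geq\sqrt{\varphi(r)}$, and so
\begin{equation}\label{tbound}
t\leq r/\sigma_*\leq r/\sqrt{\varphi(r)} .
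\end{equation}
This is impossible if we choose $K_1'>2/\sqrt{\varphi(r)}$. The later lobes of $Y$ are treated as before.

All bounds can be chosen uniformly for $r\in I$. The last claim then follows from Browder's theorem on fixed points of a continuous family of maps \cite{Br}.
\end{proof}

\begin{Pro}\label{triple}
For a pair of type $(m,r)$ the function $R$ changes sign at exactly two points $\sigma_-<0<\sigma_+$. Substitute
\[\sigma=\frac{\sigma_++\sigma_-}2+\frac{\sigma_+-\sigma_-}4\,(\lambda+\lambda^{-1}).\]
Then $X_1=Y$ and $X_2=X$ belong to a spectral triple, which satisfies \eqref{close} at the two points where $\sigma=0$.
\end{Pro}
\begin{proof}
For large $j$ we have $1\leq v_j^2\leq\varphi(Y(q_j))$. Moreover $q_j\geq(j-1)/S$, and $Y$ grows faster than every power. So $v_j-1$ decays faster than every power of $j$. The same holds for $w_j-1$. By Lemma \ref{asym}, $X$ and $Y$ are asymptotic to $\cos(a\sqrt\sigma)$ and $\cosh(b\sqrt\sigma)$ for some $a,b>0$.

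Compare $R$ with $-\sin^2(a\sqrt\sigma)\sinh^2(b\sqrt\sigma)$ on the boundary of the region
\[a|\Re\sqrt\sigma|<(n+\tfrac12)\pi,\qquad b|\Im\sqrt\sigma|<(n+\tfrac12)\pi .\]
By Rouch\'e's theorem, $R$ has $4n+2$ zeros in this region for large $n$. The same theorem gives $a\sqrt{x_j}=(j-\frac12)\pi+o(1)$, and similarly for $Y$. For large $j$, the multiple zero which we found in the $j$-th lobe of $X$ has $|X|>1$. So it keeps a definite distance from the ends of the lobe in the variable $\sqrt\sigma$. Hence the region contains the multiple zeros of the first $n$ lobes of $X$, and likewise of $Y$. Counting each of them twice leaves exactly two further zeros of $R$.

We have $R(0)=s^2>0$, while $R$ is negative at distant zeros of $X$ and of $Y$. So the two further zeros are real, say $\sigma_-<0<\sigma_+$. Since $R$ has order $\frac12$,
\[R=(\sigma-\sigma_-)(\sigma_+-\sigma)V^2\]
with a real entire function $V$. On $[\sigma_-,\sigma_+]$ we have $(1-X^2)(1-Y^2)\geq c^2$. As $X(0)=Y(0)=0$, it follows that $|X|,|Y|<1$ on this interval. Put
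\[W=\frac{\sigma_+-\sigma_-}{4i}(\lambda-\lambda^{-1})V,\qquad X_3=XY+W .\]
Then $W^2=R$, so \eqref{square} holds. On $S^1$ the three functions are real, and the Gram matrix is positive definite. This gives condition (2). At the two points where $\sigma=0$ we have $X_1=X_2=0$, and $X_3$ takes the two values $\pm s$.

It remains to check \eqref{growth}. It holds for $X_1$ and $X_2$, with $\omega_1>0$ and $\omega_2\in i\R^{>0}$. Put $x=\Re(\omega_1/\xi)$ and $y=\Re(\omega_2/\xi)$. Remove small discs of fixed radius about the zeros of $\sinh(\omega_1/\xi)\sinh(\omega_2/\xi)$ from the plane of $1/\xi$. On the remaining connected set, the quotient of $W$ by this product tends to a constant $\pm1$. We choose the sign of $V$ to make it $1$. By the maximum principle on the discs,
\[XY\pm W=\cosh\frac{\omega_1\pm\omega_2}\xi+o\big(e^{|x|+|y|}\big)\]
holds uniformly. This is \eqref{growth} for $X_3$, except when $x$ and $y$ are both large and of opposite sign. In that case $XY-W=\cosh\frac{\omega_1-\omega_2}{\xi}\,(1+o(1))$. We then use
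\[X_3\,(XY-W)=X^2+Y^2-s^2=\cosh\frac{\omega_1+\omega_2}\xi\cosh\frac{\omega_1-\omega_2}\xi+o\big(e^{2\max(|x|,|y|)}\big),\]
which determines $X_3$ with an error $o(e^{|x+y|})$.
\end{proof}

\subsection{Families of closed surfaces}
\begin{The}\label{families}
Let $g\geq2$, $m\geq2$ and $0<r<\sin\frac\pi{g+1}$. There is a Lawson symmetric CMC immersion of a closed surface of genus $g$ into $S^3$ whose spectral triple is of type $(m,r)$. Different types give different spectral triples. Its mean curvature satisfies
\[|H|\to\cot\frac\pi{2m}\quad(r\to0),\qquad |H|\to\cot\frac\pi{2m-2}\quad(r\to s),\]
and every value strictly between these limits is attained.
\end{The}
\begin{proof}
Existence follows from Propositions \ref{fixed} and \ref{triple}, Theorem \ref{main} and Corollary \ref{closing}. Exactly $m-1$ zeros of $V$ satisfy $|X|<1$, and $r$ is the largest value of $Y$ at these. So the triple determines its type.

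The Sym points are $e^{\pm i\theta}$, where
\[\cos\theta=-\frac{\sigma_++\sigma_-}{\sigma_+-\sigma_-},\]
and $|H|=|\cot\theta|$. The points $\sigma_\pm$ are the only sign changes of $R$, so they depend continuously on $(X,Y)$. By Proposition \ref{fixed} it suffices to determine the two limits, along arbitrary sequences of solutions.

We claim that $t\to0$, that $v_j\to s$ for $j<n$, and that Lemma \ref{limit} applies, with $n=m$ for $r\to0$ and $n=m-1$ for $r\to s$. Granting this, $Y\to0$ locally uniformly by \eqref{Sbound}. A subsequence of $X$ tends to a polynomial of degree $n$ with real zeros and critical values $\pm s$. This polynomial is $\pm sT_n\circ\ell$, where $T_n$ is the Chebyshev polynomial and $\ell$ is affine and increasing. So $R$ tends to $s^2(1-T_n^2\circ\ell)$, and $\ell(\sigma_\pm)\to\pm1$. As $0$ is the first zero of $X$, we get $\cos\theta\to\ell(0)=-\cos\frac\pi{2n}$. This proves the theorem.

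Let $r\to0$. Then $\varphi(r)\to s^2$ and $K_0\to1$, so $v_j\to s$ for $j<m$. By \eqref{tbound} we have $t\to0$. The $m$-th lobe contains a point where $Y>1$ and $|X|>1$. This point tends to infinity, because $Y\to0$ locally uniformly. So Lemma \ref{limit} applies with $n=m$.

Let $r\to s$. By \eqref{beta},
\[N:=\sigma_*|X'(\sigma_*)|=\beta\sqrt{\varphi(r)}\to\infty .\]
Write $X=\Pi G$, now with $\Pi$ of degree $m-1$ and $G=\prod_{j\geq m}(1-\sigma/x_j)$. The factor $G$ is positive, decreasing and convex on $[0,\sigma_*]$. At $\sigma_*$ the function $|\Pi|$ increases and $|X|$ decreases, so $|X'|\leq|\Pi G'|$ there. Hence
\begin{equation}\label{steep}
|X(\sigma)|\geq N\Big(1-\frac\sigma{\sigma_*}\Big)\prod_{j<m}\frac{|\sigma-x_j|}{\sigma_*}\qquad(0\leq\sigma\leq\sigma_*).
\end{equation}
On $[0,x_{m-1}]$ we have $|X|\leq s$. A monic polynomial of degree $m$ is at least $2(L/4)^m$ in modulus somewhere on any interval of length $L$. So \eqref{steep} forces $x_{m-1}/\sigma_*\to0$.

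By convexity $Y(x_{m-1})\to0$, and therefore $v_j\to s$ for $j\leq m-2$. Also by \eqref{steep}, $|X(\sigma_*/2)|\to\infty$, where $\sigma_*/2$ lies in the $(m-1)$-th lobe. In particular $v_1$ is bounded away from $0$. Now \eqref{Sbound} gives $\sigma_*\to\infty$, and $t\leq r/\sigma_*\to0$. So Lemma \ref{limit} applies with $n=m-1$.
\end{proof}

\begin{Cor}
Let $g\geq2$. Every $H>0$ which is not of the form $\cot\frac\pi{2m}$ is the mean curvature of a Lawson symmetric closed CMC immersion of genus $g$.
\end{Cor}

\subsection{A numerical check and open questions}
The following computation is heuristic and is not used above. For $\xi_{g,1}$ one expects $Y(\sigma)=X(-\sigma)$, with critical values $\cosh h_j$ close to $1$. Neglecting all $h_j$ gives $X=\cos(\frac\pi2\sqrt{1+\sigma})$ up to scale, and then $\sinh h_1\approx c/\sinh(\pi/\sqrt2)$. Keeping the term of order $h_1^2$ in Theorem \ref{area} yields
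\[\operatorname{Area}(\xi_{g,1})\approx k\pi^2-\frac{\pi(k-2)(3k-2)}k-\frac{32}3k\,h_1^2 .\]
For $k=2$ this is the area $2\pi^2$ of the Clifford torus. For $k=3$ it is about $21.9$, in agreement with the value computed in \cite{HS}.

The number $\cot\frac\pi{2m}$ is the mean curvature of a closed chain of $2m$ touching spheres. We expect the surfaces of Theorem \ref{families} to be the higher genus counterparts of Delaunay tori, and the case $m=2$ to contain the end points of the unstable flow of \cite{HHS}. We have not proved this. It is also open whether the pair of type $(m,r)$ is unique, and how embeddedness can be read off from a spectral triple.

\end{document}
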